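# The generating function of 1324-avoiding permutations is not D-finite

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s_n$ be the number of 1324-avoiding permutations of length $n$, and let $\mu=\lim s_n^{1/n}$. We prove that $s_n\le \mu^n n^{-c\log\log n}$ for some $c>0$ and all large $n$. It follows that $(s_n)$ is not P-recursive, as Zeilberger conjectured in 2005. The same holds for every pattern $\sigma\oplus1324\oplus\tau$. The main inequality in the proof also gives $\mu>11$.

## 1. Introduction

Bevan, Levin, Nugent, Pantone, Pudwell, Riehl and Tlachac [5] enumerated binary shrub forests avoiding a pattern of length three. They found lattice-path models in five cases and an algebraic generating function in the sixth, and asked how widespread such models are.

Behind this lies a basic question, raised by Gessel [15] and made a conjecture by Noonan and Zeilberger [19]. Are pattern-avoidance sequences *P-recursive*, that is, do they satisfy linear recurrences with polynomial coefficients? Equivalently, are their generating functions *D-finite*?

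### Previous results

The answer is yes for a single pattern of length at most four, other than 1324 and its reverse, by work of Gessel [15] and Bóna [6] together with the known Wilf equivalences. Garrabrant and Pak [13] disproved the general conjecture using a large set of patterns of length 80. Zinn-Justin [22] recently showed that the class avoiding both 4123 and 4312 is also a counterexample. To my knowledge, no counterexample with a single pattern was known; see [21]. Zeilberger conjectured in 2005 that 1324 is one [11].

Let $s_n(\tau)$ count the $\tau$-avoiding permutations of length $n$. The limit $\mu(\tau)=\lim s_n(\tau)^{1/n}$ exists and is finite, and supermultiplicativity gives $s_n(\tau)\le\mu(\tau)^n$ [2, 18]. Write $s_n=s_n(1324)$ and $\mu=\mu(1324)$.

Conway, Guttmann and Zinn-Justin [10] predicted from numerical data that $s_n\sim B\mu^n\mu_1^{\sqrt n}n^g$, with $\mu\approx11.60$ and $\mu_1<1$. A pure power law had not been rigorously excluded.

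Bevan, Brignall, Elvey Price and Pantone [4] proved $10.271\le\mu\le13.5$. Recent preprints give the lower bound $10.412$ (Norton [20], as quoted in [8]) and the upper bound $13.168$ (Brignall [8]).

### New results

**Theorem A.** The sequence $s_n(1324)$ is not P-recursive. More generally, $s_n(\sigma\oplus1324\oplus\tau)$ is not P-recursive for any permutations $\sigma,\tau$, possibly empty.

Here $\oplus$ is the direct sum. Theorem A completes the classification for patterns of length four, and gives non-P-recursive examples of every length at least four. It is deduced from the following estimate.

**Theorem B.** There is $c>0$ such that $s_n\le\mu^n\,n^{-c\log\log n}$ for all sufficiently large $n$.

The same method improves the lower bound on the growth rate.

**Theorem C.** $\mu>11$.

Theorem B excludes every power law. We do not prove the predicted stretched exponential, and we do not determine $\mu$.

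### Method

We encode a 1324-avoider as a sequence of interacting Dyck words, called layers. The main new step is a gluing construction (Section 4) that joins left and right halves of unrelated objects. It shows that we lose an unbounded factor against $\mu^n$ for each layer that can be cut at a sufficiently complicated place (Section 6). Apart from a negligible set of objects, there are few layers in total (Section 3), and one cut is complicated in at least a constant times $\log n$ of them (Sections 7 and 8).

Section 2 reformulates the staircase decomposition and the two-cell arch criterion of [4], which build on [9]. Section 7 is in the spirit of Kesten's pattern theorem [17]. The passage from fast decay to non-D-finiteness follows an idea used for cogrowth sequences in [14] and [3].

Throughout, we put
$$x=1/\mu,\qquad \rho=\sqrt x,\qquad \theta=\frac1{1-\rho}.$$
Every 132-avoider avoids 1324, so $\mu\ge4$ and $\rho\le\frac12$.

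## 2. Staircases

Fix $T\ge1$. We use letters $a_t$ (*pushes*) and $b_t$ (*pops*) for $1\le t\le T$. A *configuration* with $T$ layers consists of

- *layer words* $D_1,\dots,D_T$, where $D_t$ is a word in $a_t,b_t$;
- *shuffles* $H_0,\dots,H_T$, where $H_t$ is a word in $a_t,b_{t+1}$. The word $H_0$ uses only $b_1$, and $H_T$ uses only $a_T$.

Each letter belongs to two of these words. We require it to occur equally often in both, and we identify its $i$th occurrences in the two words. Configurations are multiplied by concatenating corresponding words.

Suppose that every $D_t$ is a Dyck word, with pushes as opening brackets. Then layer $t$ is a plane forest, possibly empty. Each node $v$ has a push $a(v)$ and a pop $b(v)$. The pushes list the nodes in preorder and the pops list them in postorder. The words *ancestor* and *descendant* are always meant strictly.

A *violation* consists of a node $y$ of layer $t$ with a descendant $y'$, and a node $z$ of layer $t+1$ with a descendant $z'$, such that in $H_t$
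$$b(z')<a(y)<b(z)<a(y'). \tag{1}$$
A *staircase* is a configuration whose layer words are Dyck words and which has no violation. We write $|X|$ for the number of nodes of $X$.

Any configuration $X$ with Dyck layer words defines a permutation $\pi(X)$ whose points are the nodes. The word $H_0H_2H_4\cdots$ lists the points from left to right, and $H_1H_3\cdots$ lists them from top to bottom.

**Lemma 1.** The permutation $\pi(X)$ avoids 1324 if and only if $X$ is a staircase. There are at most $(n+1)^T\mu^n$ staircases with $T$ layers and $n$ nodes.

*Proof.* Write $u\prec v$ if $u$ is below and to the left of $v$. Two nodes are comparable exactly when the two lists order them differently. This gives three rules.

- Nodes of one layer are comparable exactly when one is a descendant of the other. The descendant is the smaller in odd layers and the larger in even layers.
- A node $u$ of layer $t$ and a node $v$ of layer $t+1$ are comparable exactly when $b(v)<a(u)$ in $H_t$. The node in the odd layer is then the smaller.
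- Nodes in more distant layers are incomparable.

An occurrence of 1324 consists of points $p\prec q,q'\prec r$ with $q,q'$ incomparable. If $p$ were in an even layer, then $q,q'$ would both be ancestors of $r$, and hence comparable. So $p$ is in an odd layer. Similarly, $r$ is in an even layer, necessarily adjacent to that of $p$.

Each of $q,q'$ is now an ancestor of $p$ or of $r$. As they are incomparable, there is one of each kind. Name the four points $y,y',z,z'$ as in the definition of a violation. The conditions for an occurrence become: $z'$ is comparable with $y$, $y$ is incomparable with $z$, and $z$ is comparable with $y'$. These are exactly the inequalities (1).

Finally, layers $1,\dots,t$ form an initial segment of the first list for odd $t$, and of the second list for even $t$. So $\pi(X)$ and the layer sizes determine $X$. ∎

Call a staircase *tight* if all its layers are nonempty and, for $1\le t<T$, the pop of the first root of layer $t+1$ is preceded in $H_t$ by a push.

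**Lemma 2.** Every nonempty 1324-avoider $\pi$ equals $\pi(X)$ for some tight staircase $X$.

*Proof.* For odd $t$, let $O_t$ be the left-to-right order and let $\tau_t=132$. For even $t$, let $O_t$ be the top-to-bottom order and let $\tau_t=213$. Put $S_0=\emptyset$. Let $S_t$ be the longest initial segment of $O_t$ that contains $S_{t-1}$ and for which $S_t\setminus S_{t-1}$ avoids $\tau_t$.

Such a segment exists. For $t\ge2$, take the segment ending at the $O_t$-last point $r$ of $S_{t-1}$. Its new points are all $\prec r$ if $t$ is odd, and all $\succ r$ if $t$ is even, so they avoid $\tau_t$. Since a single point avoids $\tau_t$, the sets $S_t$ increase strictly until some $S_T$ is all of $\pi$.

Let layer $t$ be $S_t\setminus S_{t-1}$. In a 132-avoider, the points larger than a given point form a chain. In a 213-avoider, the smaller points do. So each layer is a forest. Ordering roots and siblings from left to right makes $O_t$ its postorder and $O_{t+1}$ its preorder. Let $H_t$ list layers $t$ and $t+1$ in the order $O_{t+1}$. The resulting $X$ has $\pi(X)=\pi$, so it is a staircase.

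For $t<T$, let $p$ be the first point after $S_t$ in $O_t$. By maximality, $p$ forms a copy of $\tau_t$ with two points of layer $t$. It is the 2 of a 132 or the 1 of a 213, so it lies between those two points in $O_{t+1}$. Hence $p$ is in layer $t+1$, and its pop follows a push in $H_t$. It is the first point of that layer in $O_t=O_{t+2}$, so it is the first root. ∎

**Lemma 3.** A product of staircases is a staircase, and it is tight if its first factor is tight. A product of tight staircases, together with the sizes of the first layers of its factors, determines the factors.

*Proof.* In (1), the nodes $y,y'$ belong to one factor. Then $b(z)$ lies in that factor, and so do $z$ and $z'$. Thus a product has no violation. The claim about tightness is immediate.

Let $X=YZ$ with $Z$ tight, and suppose that we know the size of layer $t$ of $Y$. Then we can locate the first push $e$ of layer $t$ of $Z$. By tightness, the first root of layer $t+1$ of $X$ whose pop follows $e$ is the first root of that layer of $Z$. This gives the size of layer $t+1$ of $Y$. Induction on $t$ recovers $Y$ and $Z$. Apply this at each boundary between factors. ∎

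## 3. Staircases with many layers are rare

**Lemma 4.** The number $g(n,T)$ of tight staircases with $n$ nodes and $T$ layers satisfies
$$g(n,T)\,x^n\le3n^{3/2}(1+x)^{-T/2}.$$

*Proof.* We may assume $T\le n$. Lemmas 1 and 3 give $g(n,T)^k\le n^k(kn+1)^T\mu^{kn}$. Letting $k\to\infty$ yields $g(n,T)\le n\mu^n$.

Take two tight staircases $Y,Z$ of size $n$ and a set $S\subseteq\{1,\dots,T\}$. For each $t\in S$, add a root above all of layer $t$ of $YZ$. Its push goes at the start of $D_t$ and $H_t$, and its pop goes at the end of $D_t$ and $H_{t-1}$. A new root cannot play any role in (1), and the result is tight.

The result determines $S$, as the set of layers consisting of a single tree. It therefore determines $YZ$, and leaves at most $n$ possibilities for $(Y,Z)$. Hence
$$g(n,T)^2\binom Ti\le n\,g(2n+i,T)\le3n^2\mu^{2n+i}.$$
Multiply by $x^{2n+i}$ and sum over $0\le i\le T$. This gives $(g(n,T)x^n)^2(1+x)^T\le6n^3$. ∎

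## 4. The main inequality

We define two kinds of *arcs* in $H_t$.

- For $y$ in layer $t$, let $I(y)$ be the interval from $a(y)$ to the last push of the subtree of $y$.
- For $z$ in layer $t+1$, let $J(z)$ be the interval from the first pop of the subtree of $z$ to $b(z)$.

The arc of a leaf is a single letter. Two arcs of the same kind are nested or disjoint.

A *gap* of a word is a position between consecutive letters or at either end. An arc *spans* a gap if it has letters on both sides of it. A *break* of $H_t$ is a gap spanned by no arc. For a staircase $A$, let $f_t(A)\ge1$ be the number of breaks of $H_t$, and put $F(A)=\sum_{t=0}^Tf_t(A)$.

**Proposition 5.** For all $T\ge1$ and $n\ge0$,
$$Z_T(n):=\sum_{|A|\le n}x^{|A|}\theta^{F(A)}\le(n+1)\mu^T,$$
where $A$ ranges over staircases with $T$ layers.

The proof uses the breaks as places to insert further letters. Let $h=(h_1,\dots,h_T)$ be a vector of nonnegative integers. A *left extension* of $A$ of height $h$ is obtained by inserting, for each $t$, a total of $h_t$ extra pushes $a_t$ into the breaks of $H_t$. Several may go into one break.

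The pushes preceding a break are those of an initial sequence of whole trees of layer $t$. In $D_t$ we insert the extra pushes directly after those trees. The extra letters are then exactly the unmatched letters of the layer words, so the extension determines $A$ and the choices made.

A *right extension* is defined in the same way, by inserting $h_t$ extra pops $b_t$ into the breaks of $H_{t-1}$.

Put $N(f,h)=\binom{f+h-1}{h}$. The numbers of left and right extensions of $A$ of height $h$ are, respectively,
$$\prod_{t=1}^TN(f_t(A),h_t)\qquad\text{and}\qquad\prod_{t=1}^TN(f_{t-1}(A),h_t). \tag{2}$$

The product of one left and one right extension may contain violations. We avoid them by using many factors and offsetting each layer against the next.

**Lemma 6 (gluing).** For each $h$ there are configurations $P,P'$ with the following property. For any $k\ge1$, let $L_1,\dots,L_k$ be left extensions and $R_1,\dots,R_k$ right extensions of arbitrary $T$-layer staircases, all of height $h$. Then
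$$L_1\cdots L_k\;P\;R_k\cdots R_1\;P'$$
is a staircase.

*Proof.* For $1\le i\le T$, let $L_{k+i}$ consist only of $h_t$ extra pushes $a_t$ for each $t\ge i$. Let $R_{1-i}$ consist only of $h_t$ extra pops $b_t$ for each $t\ge i$. Put $P=L_{k+1}\cdots L_{k+T}$ and $P'=R_0R_{-1}\cdots R_{1-T}$. These do not depend on $k$.

Layer $t$ has $h_t$ extra pushes in each of $L_1,\dots,L_{k+t}$, and $h_t$ extra pops in each of $R_k,\dots,R_{1-t}$. Its layer word is therefore a Dyck word, and the extra pushes in $L_i$ are matched with the extra pops in $R_{i-t}$. Call the resulting nodes *new* and all other nodes *old*. The descendants of an old node are old nodes of the same factor.

Suppose that (1) holds. If $z$ is old, then $a(y)$ lies inside an arc of one factor. Extra letters sit only in breaks, so $y$ is an old node of that factor. The violation then lies in one of the original staircases, which is impossible. The same argument applies if $y$ is old.

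So $y$ and $z$ are both new. Let $a(y)$ lie in $L_i$ and $a(z)$ in $L_j$. Then $b(y)$ lies in $R_{i-t}$ and $b(z)$ lies in $R_{j-t-1}$.

We have $a(z)<b(z')$ in $D_{t+1}$ and $b(z')<a(y)$ in $H_t$. Hence $j\le i$.

We also have $b(z)<a(y')$ in $H_t$ and $a(y')<b(y)$ in $D_t$. The right factors appear in decreasing order of index, so $j-t-1\ge i-t$. Hence $j>i$, a contradiction. ∎

We will use the negative binomial distribution
$$P_f(e)=\theta^{-f}N(f,e)\rho^e\qquad(e=0,1,2,\dots).$$
It has mean $f\rho/(1-\rho)\le f$ and variance $f\rho/(1-\rho)^2$.

*Proof of Proposition 5.* We first show that, for fixed $T$, the sum $Z_T(n)$ is bounded by a polynomial in $n$.

Let $\mathcal A$ be the set of staircases with given layer sizes, of total $m\le n$, and given break numbers $f_0,\dots,f_T$. Turn $A\in\mathcal A$ into two staircases with $T+1$ layers: $A^+$ has an empty layer added at the start, and $A^-$ has one added at the end. Then
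$$f_{t+1}(A^+)=f_t=f_t(A^-)\qquad(0\le t\le T).$$

Choose integers $e_0,\dots,e_T\ge0$ and put $h_{t+1}=e_t$. By (2), the staircases $A^+$ have altogether
$$M=|\mathcal A|\prod_{t=0}^TN(f_t,e_t)$$
left extensions of height $h$. The staircases $A^-$ have the same number of right extensions.

All these left extensions have the same letter counts, and so do all the right extensions. Lemma 6 therefore produces $M^{2k}$ distinct staircases, each with $k(2m+\sum e_t)+c_0$ nodes, where $c_0$ is independent of $k$. Apply Lemma 1, take $(2k)$th roots and let $k\to\infty$. We obtain
$$|\mathcal A|\,x^m\prod_{t=0}^TN(f_t,e_t)\rho^{e_t}\le1 .$$

By Markov's inequality, $P_f$ gives mass at least $\frac12$ to $\{0,\dots,2f-1\}$. So we may choose $e_t$ with $P_{f_t}(e_t)\ge1/(4f_t)$. Since $f_t\le n+1$, the set $\mathcal A$ contributes at most $(4n+4)^{T+1}$ to $Z_T(n)$. There are at most $(n+1)^{2T+1}$ such sets, which proves the polynomial bound.

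Now let $E$ be the staircase with one node in each layer and with $H_t=a_tb_{t+1}$ for $1\le t<T$. It is tight, so $EA$ is tight for every $A$. By Lemma 3, the map
$$(A_1,\dots,A_k)\longmapsto EA_1EA_2\cdots EA_k\qquad(|A_i|\le n)$$
is at most $(n+1)^k$-to-one. Every shuffle of $E$ is nonempty, so the image has at least $\sum F(A_i)$ breaks. Therefore
$$\big(x^TZ_T(n)\big)^k\le(n+1)^kZ_T\big(k(n+T)\big).$$
The last factor is bounded by a polynomial in $k$. Take $k$th roots and let $k\to\infty$. ∎

## 5. Proof of Theorem C

Let $\varphi,\psi$ be plane forests, and consider shuffles of the pushes of $\varphi$ with the pops of $\psi$. A *cluster* is formed from all the letters of one tree, the *host*, taken from either forest. Between any two consecutive letters of the host we insert the letters of a possibly empty sequence of whole trees of the other forest.

Call a shuffle *nested* if it is a concatenation of clusters. This decomposition is unique, because the first letter of a cluster identifies its host. In a nested shuffle, two letters of one tree never alternate with two letters of another, so (1) cannot occur. Each cluster is followed by a break.

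Let $M(\varphi,\psi)$ be the sum of $\theta^{\text{number of clusters}}$ over all nested shuffles. It depends only on the two sequences of tree sizes, and it is symmetric in $\varphi,\psi$.

Let $G_m$ be the symmetric matrix with entries $\rho^{|\varphi|+|\psi|}M(\varphi,\psi)$, indexed by the forests with at most $m$ nodes. Let $w$ be the vector with entries $\rho^{|\varphi|}$. Restrict Proposition 5 to staircases with nested shuffles and layers of size at most $m$. This gives
$$\langle w,G_m^{T-1}w\rangle\le(mT+1)\mu^T\qquad\text{for all }T.$$
Since $G_m$ is nonnegative and $w$ is positive, the largest eigenvalue of $G_m$ is at most $\mu$. By symmetry of $G_m$, we have $\langle v,G_mv\rangle\le\mu\langle v,v\rangle$ for every $v$.

Take $v(\varphi)=u(\varphi)\rho^{-|\varphi|}$ with $u\ge0$, and let $m\to\infty$:
$$\sum_{\varphi,\psi}M(\varphi,\psi)\,u(\varphi)u(\psi)\le\mu\sum_\varphi u(\varphi)^2\mu^{|\varphi|}. \tag{3}$$

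Give a tree with $k$ nodes the weight $\alpha\beta^{k-1}$, where $\alpha=0.2661$ and $\beta=1/8$. Let $u(\varphi)$ be the product of the weights of the trees of $\varphi$. Plane trees are counted according to their number of edges by $\operatorname{Cat}(z)=2/(1+\sqrt{1-4z})$.

Suppose that $\mu\le11$. The sum on the right of (3) is a geometric series with ratio
$$\mu\alpha^2\operatorname{Cat}(\mu\beta^2)\le11\alpha^2\operatorname{Cat}(11/64)=8(4-\sqrt5)\,\alpha^2<0.9993 .$$
So the right side is finite.

The total weight of all trees is $U=\alpha\operatorname{Cat}(1/8)=\alpha(4-2\sqrt2)$, which lies between $0.3117$ and $0.3118$. Thus $0.7264<4\beta/(1-U)<1$. The total weight of all clusters is
$$V=2\alpha\operatorname{Cat}\!\Big(\frac\beta{1-U}\Big)>\frac{4\alpha}{1+\sqrt{0.2736}}>\frac{1.0644}{1.5231}>0.6988 .$$
On the other hand, $1/\theta\le1-1/\sqrt{11}<0.6985$. So $\theta V>1$, and the left side of (3), which equals $\sum_{j\ge0}(\theta V)^j$, is infinite. This contradiction proves $\mu>11$. ∎

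## 6. Cuts

A *cut* of a staircase $X$ is a factorisation $X=LR$ into configurations. A node is *left* if both its letters lie in $L$, *right* if both lie in $R$, and *open* otherwise. Descendants of left nodes are left, and descendants of right nodes are right.

Let $A$ and $B$ be the staircases formed by the left nodes and by the right nodes. Let $h_t$ be the number of open nodes in layer $t$.

Call the cut *clean* if

- no push of an open node lies in $J(z)$ for a left node $z$, and
- no pop of an open node lies in $I(y)$ for a right node $y$.

An open node is never a descendant of a left or right node. So for a clean cut, $L$ is a left extension of $A$ and $R$ is a right extension of $B$, both of height $h$. Define the *complexity* of the cut in $H_t$ by
$$\kappa_t=f_t(A)+h_t+h_{t+1}\qquad(1\le t<T).$$

We prove three facts: cuts of high complexity are rare, few positions have low complexity, and clean cuts are easy to construct.

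**Lemma 7.** There is an absolute constant $C>1$ such that
$$x^n\sum\ \prod_{t=1}^{T-1}\kappa_t^{1/4}\le(n+1)^2C^T,$$
where the sum is over all clean cuts of all staircases with $T$ layers and $n$ nodes.

*Proof.* We first show that
$$P_f(e)\sqrt{f+e}\le C_0:=6/\rho\qquad(f\ge1,\ e\ge0). \tag{4}$$
If $e<f\rho/2$, then $e$ is less than half the mean. Chebyshev's inequality gives $P_f(e)\le4/(f\rho)$, and (4) follows. If $e\ge f\rho/2$, then $e\ge1$, and Stirling's bounds give
$$P_f(e)=\frac f{f+e}\binom{f+e}e\rho^e(1-\rho)^f\le\frac f{f+e}\sqrt{\frac{f+e}{fe}}\le\frac1{\sqrt e}.$$
Again (4) follows.

Since every $f_t(A)\ge1$, we have $\kappa_t\le(f_t(A)+h_t)(f_{t+1}(A)+h_{t+1})$. Hence
$$\prod_{t<T}\kappa_t^{1/4}\le\prod_{t=1}^T\sqrt{f_t(A)+h_t}.$$
Also $x^n=x^{|A|+|B|}\prod_t\rho^{2h_t}$. By (2), the quantity to be bounded is at most
$$\sum_{|A|,|B|\le n}x^{|A|+|B|}\prod_{t=1}^T\ \sum_{e\ge0}\Big(N(f_t(A),e)\rho^e\sqrt{f_t(A)+e}\Big)\Big(N(f_{t-1}(B),e)\rho^e\Big).$$
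By (4), the sum over $e$ is at most $C_0\,\theta^{f_t(A)+f_{t-1}(B)}$. The total is therefore at most $C_0^TZ_T(n)^2$. Proposition 5 gives the result with $C=C_0\mu^2$. ∎

**Lemma 8.** Fix a staircase $X$, an index $1\le t<T$ and an integer $K\ge1$. The clean cuts of $X$ with $\kappa_t\le K$ split $H_t$ at no more than $(K+4)^{2K}$ different gaps.

*Proof.* We define $K+3$ possible moves from a gap of $H_t$, in terms of $X$ alone. Let $e$ be the next letter.

- Step over $e$.
- If $e=a(y)$, jump to the end of $I(y)$.
- For each $0\le d\le K$: if $e$ lies in $J(z)$ for a node $z$ with exactly $d$ ancestors, jump to the end of $J(z)$. There is at most one such $z$.

It suffices to show that the position of a clean cut with $\kappa_t\le K$ can be reached from the start of $H_t$ in at most $2K$ moves.

Consider the prefix of $H_t$ that belongs to $L$. Call the arcs of left nodes *left arcs*; they lie in this prefix. Call a gap of the prefix *free* if no left arc spans it. Since $L$ is a left extension of $A$, there are $f_t(A)+h_t\le K$ free gaps, including both ends. We show that from any free gap $\gamma$ other than the last, at most two moves lead to a later free gap.

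Call a left node $z$ of layer $t+1$ *maximal* if it has no left ancestor. Its ancestors are then open, so it has at most $h_{t+1}\le K$ of them. We use the following observation.

$(*)$ If $z$ is maximal, any left arc spanning the gap after $J(z)$ is an arc $I(y)$ that begins before $J(z)$.

Indeed, maximality excludes $J$-arcs. An $I$-arc that begins inside $J(z)$ and ends after it would give a violation.

Let $e$ be the letter following $\gamma$. There are three cases.

1. *The letter $e$ is the push of an open node.* It lies in no left arc, so the gap after it is free.

2. *The letter $e$ is a pop.* It lies in $J(z)$ for some maximal $z$, and this arc begins at $\gamma$. By $(*)$, a left arc spanning the gap after $J(z)$ would also span $\gamma$. So that gap is free.

3. *The letter $e$ is $a(y)$ with $y$ left.* Jump to the gap $\gamma'$ after $I(y)$. No left $I$-arc spans $\gamma'$, since it would belong to an ancestor of $y$ and would span $\gamma$. If $\gamma'$ is not free, it is therefore spanned by $J(z)$ for some maximal $z$. Jump to the gap after $J(z)$. By $(*)$, a left arc spanning this gap would be an $I$-arc spanning $\gamma'$. So this gap is free. ∎

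To construct clean cuts, list the letters as
$$c_1,c_2,\dots,c_{2T}=b_1,a_1,b_2,a_2,\dots,b_T,a_T .$$
For $1\le j<2T$, let $W_j$ be the word of $X$ in the letters $c_j,c_{j+1}$. Thus $W_{2t-1}=D_t$ and $W_{2t}=H_t$.

Choose an index $p$, and an integer $\ell_p$ between $0$ and the number of occurrences of $c_p$. Working outwards from $p$, we define a cut in which $L$ contains $\ell_j$ copies of $c_j$ for every $j$.

- For $j\ge p$, split $W_j$ just after its $\ell_j$th letter $c_j$, or at its start if $\ell_j=0$. This defines $\ell_{j+1}$.
- For $j<p$, split $W_j$ just before its $(\ell_{j+1}+1)$st letter $c_{j+1}$, or at its end if there is no such letter. This defines $\ell_j$.

Split $H_0$ after $\ell_1$ letters and $H_T$ after $\ell_{2T}$ letters. We call this the cut *generated by* $(p,\ell_p)$.

**Lemma 9.** Every generated cut is clean.

*Proof.* For $j\ge p$, the left part of $W_j$ is empty or ends with $c_j$. For $j<p$, the right part of $W_j$ is empty or begins with $c_{j+1}$.

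Suppose that $y$ is open in layer $t$, that $z$ is left, and that $b(z')<a(y)<b(z)$ for some descendant $z'$ of $z$.

- If $2t\ge p$, the left part of $H_t$ ends with a push $a(y')$.
- If $2t<p$, the right part of $D_t$ contains $b(y)$, so it is nonempty and begins with a push $a(y')$.

In both cases $a(y')$ follows $b(z)$ in $H_t$, and lies between $a(y)$ and $b(y)$ in $D_t$. This is a violation.

Now suppose that $z$ is open in layer $t+1$, that $y$ is right, and that $a(y)<b(z)<a(y')$ for some descendant $y'$ of $y$.

- If $2t<p$, the right part of $H_t$ begins with a pop $b(z')$.
- If $2t\ge p$, the left part of $D_{t+1}$ contains $a(z)$, so it is nonempty and ends with a pop $b(z')$.

In both cases $b(z')$ precedes $a(y)$ in $H_t$, and lies between $a(z)$ and $b(z)$ in $D_{t+1}$. This is again a violation. ∎

## 7. Regular staircases

By the entropy bound for binomial sums, we can fix $\delta\in(0,1)$ such that
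$$\sum_{i\le\delta m}\binom{2m}i\le(1+x)^{m/2}\qquad\text{for all }m\ge1 .$$
Call a staircase with $n$ nodes *regular* if, for every $1\le j<2T$, each interval of $W_j$ containing $m\ge\sqrt n$ letters $c_j$ contains at least $\delta m$ letters $c_{j+1}$.

**Lemma 10.** The number of staircases with $T$ layers and $n\ge1$ nodes that are not regular is at most
$$\mu^n\,T(2n+1)^{T+4}(1+x)^{-\sqrt n/2}.$$

*Proof.* We first show how to add a leaf $\nu$ to layer $t$ with its pop in any prescribed gap of $H_{t-1}$.

If no pop precedes the gap, put $a(\nu)b(\nu)$ at the start of $D_t$ and $a(\nu)$ at the start of $H_t$. Then $\nu$ is an isolated node and creates no violation.

Otherwise let $b(v)$ be the last pop before the gap. Insert $a(\nu)b(\nu)$ directly after $b(v)$ in $D_t$, so that $\nu$ has the same ancestors as $v$. In $H_t$, insert $a(\nu)$ directly after the last push $a(v')$ of the subtree of $v$. A leaf can appear in (1) only as $z'$ or $y'$. In the first case $v$ could replace it, and in the second case $v'$ could. So no violation is created.

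Fix $j$ and $m$ with $\sqrt n\le m\le n$. Let $\mathcal X$ be the set of staircases with $T$ layers and $n$ nodes in which some interval of $W_j$ has exactly $m$ letters $c_j$ and fewer than $\delta m$ letters $c_{j+1}$. Fix one such interval for each $X\in\mathcal X$. For any subset $S$ of its $m$ letters $c_j$, form $X_S$ as follows.

- If $c_j=b_t$, add a leaf to layer $t$ in the gap of $H_{t-1}$ after each letter of $S$.
- If $c_j=a_t$, add a leaf to layer $t+1$ in the gap of $H_t$ after each letter of $S$.

In both cases, each letter of $S$ is now directly followed in $W_j$ by a new letter $c_{j+1}$.

The new letters $c_{j+1}$ lie in a block of fewer than $2m$ successive occurrences of $c_{j+1}$, of which fewer than $\delta m$ are old. There are at most $4n^2(1+x)^{m/2}$ ways to specify this block and its old members. These data identify the new leaves in $X_S$, and hence determine $X$ and $S$.

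Sum the weights $x^{n+|S|}$, and apply Lemma 1 to all sizes up to $2n$:
$$|\mathcal X|\,x^n(1+x)^m\le4n^2(1+x)^{m/2}(2n+1)^{T+1}.$$
Summing over the at most $2Tn$ pairs $(j,m)$ proves the lemma. ∎

## 8. Proof of Theorem B

Put $\Lambda=\log n\,\log\log n$ and $T=\lfloor\varepsilon\Lambda\rfloor$, where $\varepsilon>0$ is a constant chosen below. Let $n$ be large.

Appending empty layers does not change $\pi(X)$. So, by Lemma 2, each 1324-avoider of length $n$ comes from a staircase of one of three kinds:

1. a tight staircase with at least $T$ layers;
2. a staircase with $T$ layers that is not regular;
3. a regular staircase with $T$ layers whose last layer is empty.

Lemmas 4 and 10 bound the first two kinds. Let $X$ be of the third kind. We find a clean cut of $X$ whose complexity is large in many shuffles.

Some letter $c_p$ occurs at least $n/T$ times. Put
$$d=\lceil n^{3/4}\rceil,\qquad Q=\lfloor n^{1/8}\rfloor,\qquad r=\Big\lfloor\frac{\log n}{4\log(1/\delta)}\Big\rfloor .$$
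Then $Qd\le n/T$ and $\delta^rd\ge\sqrt n$. Consider the $Q$ cuts generated by $(p,d),(p,2d),\dots,(p,Qd)$. They are clean by Lemma 9.

We claim that for $0\le i\le r$ we have $p+i\le2T-2$, and $\ell_{p+i}$ increases by at least $\delta^id$ from each of these cuts to the next. This holds for $i=0$, because the last layer is empty.

Suppose that it holds for some $i<r$. The interval of $W_{p+i}$ between two consecutive cuts contains at least $\delta^id\ge\sqrt n$ letters $c_{p+i}$. By regularity it contains at least $\delta^{i+1}d$ letters $c_{p+i+1}$. In particular this letter occurs in $X$, so it does not belong to the last layer. This proves the claim.

At least $r/2$ of the indices $p,\dots,p+r$ are even. So for at least $r/2$ values of $t<T$, our cuts split $H_t$ at $Q$ distinct gaps.

Take $K=\lfloor\sqrt{\log n}\rfloor$. For large $n$ we have $(K+4)^{2K}\le Q/2$. By Lemma 8, for each of these values of $t$, at least half the cuts have $\kappa_t>\sqrt{\log n}$. By averaging, one cut has this property for at least $r/4$ values of $t$. All complexities are at least 1, so this cut satisfies
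$$\prod_{t<T}\kappa_t^{1/4}\ge(\log n)^{r/32}\ge e^{c_1\Lambda},$$
where $c_1>0$ depends only on $\delta$.

By Lemma 7, there are at most $\mu^n(n+1)^2C^Te^{-c_1\Lambda}$ staircases of the third kind. Choose $\varepsilon=c_1/(2\log C)$. Adding the three bounds gives
$$\frac{s_n}{\mu^n}\le O(n^{3/2})(1+x)^{-T/2}+T(2n+1)^{T+4}(1+x)^{-\sqrt n/2}+(n+1)^2e^{-c_1\Lambda/2}.$$
For some $c>0$ and all large $n$, the right side is at most $e^{-c\Lambda}=n^{-c\log\log n}$. ∎

## 9. Proof of Theorem A

Say that a pattern $\tau$ of length at least two has *rapid decay* if $s_n(\tau)/\mu(\tau)^n=O(n^{-k})$ for every $k$. By Theorem B, the pattern 1324 has rapid decay.

We use the theorem of André, Chudnovsky and Katz in the following form (see [12, §4.1]). A D-finite power series with integer coefficients and positive radius of convergence is a G-function, and its minimal differential equation is Fuchsian with rational exponents.

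**Lemma 11.** If $\tau$ has rapid decay, then $\Phi(z)=\sum s_n(\tau)z^n$ is not D-finite.

*Proof.* Let $R=1/\mu(\tau)$. By rapid decay, every derivative of $\Phi$ is bounded on $[0,R)$. By Pringsheim's theorem, $\Phi$ is singular at $R$.

Suppose that $\Phi$ is D-finite. By the theorem just quoted, for small $w>0$ there is a convergent expansion
$$\Phi(R-w)=\sum_{s,i}c_{s,i}\,w^s(\log w)^i .$$
Here $i$ ranges over a finite set of nonnegative integers, and $s$ over finitely many sets $s_0+\mathbb Z_{\ge0}$ with $s_0\in\mathbb Q$.

The terms with $i=0$ and $s\in\mathbb Z_{\ge0}$ sum to an analytic function, so some other term is nonzero. Among the other nonzero terms, take the least $s$, and then the greatest $i$. Let $k>s$ be a positive integer.

As $w\to0$, the $k$th derivative of the chosen term is asymptotic to a nonzero multiple of $w^{s-k}(\log w)^{i'}$, where $i'=i-1$ if $s\in\mathbb Z_{\ge0}$ and $i'=i$ otherwise. This dominates the $k$th derivative of the rest of the expansion. So $\Phi^{(k)}$ is unbounded on $[0,R)$, a contradiction. ∎

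This proves that $s_n(1324)$ is not P-recursive.

For the longer patterns we use two known results, both stated in reversed form in [1]. Let $\sigma,\tau$ be nonempty, and put $\lambda_1=\mu(\sigma\oplus1)$ and $\lambda_2=\mu(1\oplus\tau)$.

- Every $(\sigma\oplus1\oplus\tau)$-avoider can be partitioned into a $(\sigma\oplus1)$-avoider and a $(1\oplus\tau)$-avoider [16].
- We have $\mu(\sigma\oplus1\oplus\tau)=(\sqrt{\lambda_1}+\sqrt{\lambda_2})^2$ [7, Theorem 4.2].

Put $q=\sqrt{\lambda_1}/(\sqrt{\lambda_1}+\sqrt{\lambda_2})\in(0,1)$. Choosing the positions and values of the two parts gives
$$\frac{s_n(\sigma\oplus1\oplus\tau)}{\mu(\sigma\oplus1\oplus\tau)^n}\le\sum_{i=0}^n\left[\binom niq^i(1-q)^{n-i}\right]^2\frac{s_i(\sigma\oplus1)}{\lambda_1^i}\cdot\frac{s_{n-i}(1\oplus\tau)}{\lambda_2^{n-i}} .$$
Both fractions on the right are at most 1. The terms with $i<qn/2$ or $n-i<(1-q)n/2$ have exponentially small total. Hence, if either $\sigma\oplus1$ or $1\oplus\tau$ has rapid decay, so does $\sigma\oplus1\oplus\tau$.

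Apply this first to $1324\oplus\tau=132\oplus1\oplus\tau$, and then to $\sigma\oplus1324\oplus\tau=\sigma\oplus1\oplus(213\oplus\tau)$. Omit the corresponding step if $\tau$ or $\sigma$ is empty. All these patterns have rapid decay, and Lemma 11 completes the proof. ∎

## References

1. M. Albert, J. Pantone, V. Vatter, *On the growth of merges and staircases of permutation classes*, arXiv:1608.06969.
2. R. Arratia, *On the Stanley–Wilf conjecture for the number of permutations avoiding a given pattern*, Electron. J. Combin. 6 (1999), N1.
3. J. Bell, M. Mishna, *On the complexity of the cogrowth sequence*, J. Comb. Algebra 4 (2020).
4. D. Bevan, R. Brignall, A. Elvey Price, J. Pantone, *A structural characterisation of Av(1324) and new bounds on its growth rate*, European J. Combin. 88 (2020), 103115.
5. D. Bevan, D. Levin, P. Nugent, J. Pantone, L. Pudwell, M. Riehl, ML Tlachac, *Pattern avoidance in forests of binary shrubs*, Discrete Math. Theor. Comput. Sci. 18:2 (2016), #8.
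6. M. Bóna, *Exact enumeration of 1342-avoiding permutations: a close link with labeled trees and planar maps*, J. Combin. Theory Ser. A 80 (1997).
7. M. Bóna, *New records in Stanley–Wilf limits*, European J. Combin. 28 (2007).
8. R. Brignall, *Shuffle automata and the growth of 1324-avoiding permutations*, arXiv:2610.02535.
9. A. Claesson, V. Jelínek, E. Steingrímsson, *Upper bounds for the Stanley–Wilf limit of 1324 and other layered patterns*, J. Combin. Theory Ser. A 119 (2012).
10. A. R. Conway, A. J. Guttmann, P. Zinn-Justin, *1324-avoiding permutations revisited*, Adv. Appl. Math. 96 (2018).
11. M. Elder, V. Vatter, *Problems and conjectures presented at the Third International Conference on Permutation Patterns*, arXiv:math/0505504.
12. S. Fischler, T. Rivoal, *On the values of G-functions*, Comment. Math. Helv. 89 (2014); arXiv:1103.6022.
13. S. Garrabrant, I. Pak, *Pattern avoidance is not P-recursive*, arXiv:1505.06508.
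14. S. Garrabrant, I. Pak, *Words in linear groups, random walks, automata and P-recursiveness*, J. Comb. Algebra 1 (2017).
15. I. M. Gessel, *Symmetric functions and P-recursiveness*, J. Combin. Theory Ser. A 53 (1990).
16. V. Jelínek, P. Valtr, *Splittings and Ramsey properties of permutation classes*, Adv. Appl. Math. 63 (2015).
17. H. Kesten, *On the number of self-avoiding walks*, J. Math. Phys. 4 (1963).
18. A. Marcus, G. Tardos, *Excluded permutation matrices and the Stanley–Wilf conjecture*, J. Combin. Theory Ser. A 107 (2004).
19. J. Noonan, D. Zeilberger, *The enumeration of permutations with a prescribed number of "forbidden" patterns*, Adv. Appl. Math. 17 (1996).
20. Norton, *A new lower bound for the growth rate of Av(1324)*, arXiv:2608.20292.
21. V. Vatter, *An assortment of problems in permutation patterns: unimodality, equivalence, derangements, and sorting*, arXiv:2602.16355.
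22. P. Zinn-Justin, *q-Difference equations for two classes of pattern avoiding permutations*, arXiv:2608.09078.
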